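# Proof of the Quantum Boomerang Effect in the Kicked Rotor

Claude

*Autonomous unpublished manuscript*

**Abstract.** The average momentum of a kicked atomic cloud can leave zero and then return to it permanently. The existing theory of this "quantum boomerang" effect assumes that the cloud relaxes to the Floquet diagonal ensemble. We prove this relaxation, and with it the return, for the deterministic cosine-kicked rotor at every kick strength and every Diophantine period. No time average or added randomness is used, and the quasimomentum distribution may be arbitrarily narrow. The central step is a nondegeneracy theorem: at almost every quasimomentum, no two Floquet states have the same mean momentum. We also address the open question of asymmetric quasimomentum distributions. An exact sum rule shows that the root-mean-square miss of a boosted cloud is at least half the launch momentum. For Gaussian clouds, every sufficiently small boost generically destroys the return.

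---

Anderson localization [1] constrains where a wave packet ends up as well as how far it spreads. Prat, Delande, and Cherroret predicted that the disorder-averaged position of a launched packet turns around and settles where it started [2]. Tessieri *et al.* carried the prediction over to momentum space in the quantum kicked rotor (QKR) [3], where Sajjad *et al.* observed it and identified the roles of time-reversal symmetry and Floquet gauge [4]. Later work broadened the symmetry conditions [5,6] and the range of models [7].

The symmetry arguments of Refs. [4–6] identify the late-time value, provided that one exists. In the QKR this requires two properties: (i) dynamical localization [8], and (ii) decay of the beats between Floquet states under quasimomentum averaging. Bourgain proved localization for weak kicks [9]. Shi and Wen recently treated every coupling in the nearest-neighbor tangent model [10], and Jian, Shi, and Yan treated bounded monotone potentials [11]. These theorems do not cover strong cosine kicks, and they do not address (ii). That property is an explicit assumption of Ref. [4], and it does not follow from localization alone: each quasimomentum component oscillates forever, and only one real parameter is available to dephase infinitely many frequencies.

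We prove that the QKR relaxes to the diagonal ensemble, which makes the boomerang effect a theorem with no dynamical assumption. We then take up a question left open in Ref. [4]: does the return survive when the quasimomentum distribution is asymmetric?

We use dimensionless variables with $[x,p]=i\hbar$, where the effective Planck constant $\hbar$ is proportional to the kick period. In the Floquet gauge $\alpha\in[0,1]$, one cycle is

$$U_\alpha=F^{1-\alpha}WF^{\alpha},\qquad F^t=e^{-itp^2/2\hbar},\qquad W=e^{-iK\cos x/\hbar}.\tag{1}$$

Throughout, $K>0$ is arbitrary and the period is Diophantine: for some $\gamma,\nu>0$,

$$\operatorname{dist}(k\hbar/2\pi,\mathbb Z)\ge\gamma k^{-\nu}\qquad(k=1,2,\dots).\tag{2}$$

Almost every $\hbar$ qualifies. So does the nominal value $\hbar=10$ of Ref. [4], because $\pi$ has finite irrationality measure [12].

Write $p=\hbar(l+\beta)$, with $l\in\mathbb Z$ and conserved quasimomentum $\beta\in[-\frac12,\frac12)$. A *state* is a measurable family of positive matrices $\rho_\beta$ with $\int\operatorname{Tr}\rho_\beta\,d\beta=1$ and $\rho_\beta(l,l)\le C_s(1+|l|)^{-s}$ for every $s$. This includes Gaussian wave packets and both preparations of Ref. [4], with any bounded quasimomentum density. An *observable* is a measurable family $O_\beta$ whose matrix elements grow at most polynomially, uniformly in $\beta$. Examples are momentum, kinetic energy, and the population of a momentum window. We write $\langle O\rangle_n$ for the expectation value after $n$ cycles.

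**Theorem 1 (relaxation and return).** *For every state, observable, and gauge,*

$$\lim_{n\to\pm\infty}\langle O\rangle_n=\int d\beta\sum_j\langle\varphi_j^\beta|\rho_\beta|\varphi_j^\beta\rangle\langle\varphi_j^\beta|O_\beta|\varphi_j^\beta\rangle,\tag{3}$$

*where $\varphi_j^\beta$ are the eigenstates of $U_\alpha$ at quasimomentum $\beta$. In particular, if the state is time-reversal symmetric and $\alpha=1/2$, then $\langle p\rangle_n\to0$.*

The obstacle to Eq. (3) is a possible degeneracy. The slope of a quasienergy with respect to $\beta$ is proportional to the mean momentum of its Floquet state. Two states with equal mean momenta could therefore beat at the same frequency across a finite fraction of the cloud, and that beat would never decay. Our main technical result excludes this.

**Theorem 2 (nondegeneracy).** *For almost every $\beta$, the Floquet spectrum is pure point and simple, and the mean momenta $\langle\varphi_j^\beta|p|\varphi_j^\beta\rangle$ are pairwise distinct.*

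We prove it by making $\beta$ complex, as in Thomas's argument against flat bands [13]. Liu used complex Bloch varieties to exclude coincidences between bands of periodic graph operators [14]. Those arguments start from bands that are analytic on the real axis, which dense point spectrum does not provide. Here the spectrum becomes discrete away from the real axis. We show that the physical eigenvalues and mean momenta are nontangential boundary values of the complex eigenvalues and their logarithmic derivatives. A boundary uniqueness theorem then replaces analytic continuation.

We now turn to asymmetric distributions. Fix $\alpha=1/2$ and a time-reversal symmetric state. Displace it by $\phi$ in position and boost it by $q$ in momentum, which moves the center of its quasimomentum distribution to $q/\hbar$ modulo 1. Define the miss of the displaced state by $\Delta(q,\phi)=\langle p\rangle_\infty-\langle p\rangle_0$. Let $a=\langle e^{i(x+p/2)}\rangle$ in the undisplaced state. At $q=0$ the first kick delivers momentum $K\operatorname{Im}(ae^{i\phi})$, so $K|a|$ is the largest launch momentum.

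**Theorem 3 (sum rule).** *The miss is odd and $4\pi$-periodic in $q$, and*

$$\Delta(q,\phi)=K\operatorname{Re}(ae^{i\phi})\sin(q/2)+\Delta_\perp(q,\phi),\tag{4}$$

*where $\Delta_\perp$ is orthogonal to the four harmonics $e^{\pm i\phi\pm iq/2}$. Consequently,*

$$\left[\int_0^{4\pi}\!\frac{dq}{4\pi}\int_0^{2\pi}\!\frac{d\phi}{2\pi}\,\Delta^2\right]^{1/2}\ge\frac{K|a|}{2}.\tag{5}$$

*Suppose also that $a\ne0$ and that the state is a centered Gaussian mixture, over $\beta\in\mathbb R$, of waves $e^{i\beta x}u(x)$ with $u$ real, periodic, and analytic. Then, apart from finitely many offsets $\phi$, the miss vanishes for only finitely many $q$ per period.*

For such clouds, every sufficiently small nonzero boost spoils the return. Asymmetric distributions therefore do not show the boomerang effect in general, however strong the kicks. There are exact exceptions: oddness and periodicity give $\Delta=0$ whenever $q\in2\pi\mathbb Z$, and the corresponding centers are dense in the Brillouin zone.

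In summary, quasimomentum averaging alone drives the kicked rotor to its diagonal ensemble, and the return follows from the symmetry found in Ref. [4]. Equation (4) has no adjustable parameter and could be tested with a moving kicking lattice. Our results concern ideal $\delta$-kicks without interactions, and they give no rate of convergence. Theorem 3 treats asymmetry produced by a boost and does not classify all asymmetric distributions. The rate and the full classification remain open.

## Appendix A: Relaxation to the Diagonal Ensemble

Here we fix notation, state the localization bound, and deduce Theorem 1 from Theorem 2.

Let $e_l$ be the momentum basis of $\ell^2(\mathbb Z)$, with $Le_l=le_l$ and $Se_l=e_{l+1}$. Put $\kappa=K/\hbar$ and $b=-\hbar\beta$. At quasimomentum $\beta$,

$$U_\alpha=e^{-i\hbar\beta^2/2}F^{1-\alpha}V_bF^{\alpha-1},\qquad V_b=V_0e^{ibL},\qquad V_0=We^{-i\hbar L^2/2}.$$

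Since $F$ is diagonal, it suffices to study $V_b$. It obeys

$$S^{-l}V_bS^l=e^{i(bl-\hbar l^2/2)}V_{b-\hbar l}.\tag{A1}$$

The symbol $\mathbb E$ denotes the uniform average over $b\in[0,2\pi]$, and over any other phase introduced below.

Let $P_-$ project onto $l<0$, and put $P_+=1-P_-$. The block $P_+WP_-$ is trace class. The block $P_-WP_-$ is invertible on $\operatorname{Ran}P_-$. Indeed, the operators $W_\pm=e^{-i\kappa S^{\pm1}/2}$ are triangular, so

$$P_-WP_-=(P_-W_+P_-)(P_-W_-P_-),\tag{A2}$$

and the factors have inverses $P_-W_\pm^{-1}P_-$. By translation invariance, the cut may be placed at any site.

Let $E_b$ be the spectral measure of $V_b$, and let $Q_b(l,m)\le1$ be the total variation of $\langle e_l,E_b(\cdot)e_m\rangle$. Appendix E proves the following, independently of Theorems 1–3.

**Localization bound.** *There are $C,c,\sigma>0$ such that*

$$\mathbb E\,Q_b(l,m)\le Ce^{-c|l-m|^\sigma}.\tag{A3}$$

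*For almost every $b$, the spectrum is pure point and each eigenprojection $P_\lambda$ has $\|P_\lambda e_l\|$ decaying exponentially in $|l|$.*

In particular, $P_\lambda$ has finite rank and $LP_\lambda$ is bounded. Choose an orthonormal eigenbasis $\varphi_j$, with eigenvalues $\lambda_j$, that diagonalizes each $P_\lambda LP_\lambda$. Put $\mu_j=\langle\varphi_j,L\varphi_j\rangle$ and $P_j=|\varphi_j\rangle\langle\varphi_j|$. Theorem 2 says that for almost every $b$ the $\lambda_j$ are distinct, and so are the $\mu_j$.

*Beat frequencies avoid null sets.* Let $\mathcal N$ be a null subset of the unit circle. We claim that, for almost every $b$, no ratio $\zeta=\lambda_i/\lambda_j$ with $i\ne j$ lies in $\mathcal N$.

For eigenpairs $(\lambda,\varphi)$ at $b$ and $(\lambda',\varphi')$ at $b+t$, unitarity gives

$$\frac{\lambda'}{\lambda}\langle\varphi,\varphi'\rangle=\langle\varphi,e^{itL}\varphi'\rangle=\langle\varphi,\varphi'\rangle+it\langle\varphi,L\varphi'\rangle+O\big(t^2\|L\varphi\|\|L\varphi'\|\big).\tag{A4}$$

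Regard the triples $(b,\varphi_i,\varphi_j)$ with $\mu_i\ne\mu_j$ as a subset of the separable metric space $\mathbb R\times D(L)^2$, using the graph norm on $D(L)$. By Eq. (A4), each triple has a neighborhood in which any two triples satisfy $|\zeta-\zeta'|\ge c|b-b'|$. Here $c$ is half the value of $|\mu_i-\mu_j|$ at the center.

Countably many such neighborhoods cover all the triples. On each of them $b$ is a Lipschitz function of $\zeta$, and Lipschitz functions map null sets to null sets. This proves the claim.

*Convergence.* Absorb $F^{1-\alpha}$ into $\rho_\beta$ and $O_\beta$. Then

$$\operatorname{Tr}(O_\beta V_b^n\rho_\beta V_b^{-n})=\int\zeta^n\,d\Xi_\beta(\zeta),\qquad \Xi_\beta=\sum_{i,j}\operatorname{Tr}(O_\beta P_i\rho_\beta P_j)\,\delta_{\lambda_i/\lambda_j}.$$

Positivity gives $|\rho_\beta(m,m')|\le r_mr_{m'}$, with $r_m$ decaying faster than any power. For some $s$, the total variation therefore satisfies

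$$\|\Xi_\beta\|\le C\Big[\sum_{l,m}(1+|l|)^sQ_b(l,m)\,r_m\Big]^2.\tag{A5}$$

This is integrable over any bounded interval of $b$, by Eq. (A3), $Q_b^2\le Q_b$, and Minkowski's inequality. Hence $\Xi=\int\Xi_\beta\,d\beta$ is a finite complex measure.

By the claim, the terms with $i\ne j$ form an absolutely continuous measure. Its Fourier coefficients vanish as $n\to\pm\infty$ by the Riemann–Lebesgue lemma. The terms with $i=j$ give Eq. (3).

*Return.* The last step is the symmetry argument of Ref. [4]. Complex conjugation in position space sends $U_{1/2}$ to its inverse and $p$ to $-p$. A state invariant under it has $\langle p\rangle_{-n}=-\langle p\rangle_n$. The two limits in Eq. (3) agree, so both are zero. ∎

## Appendix B: Floquet Eigenvalues at Complex Quasimomentum

Here we show that two branches of complex eigenvalues can never coincide identically or have a constant ratio.

Put $w=e^{ib}$ and $L_\pm=\max(\pm L,0)$. For $|w|<1$ the operator $V_0w^L$ is unbounded, so we use the bounded form of its eigenvalue problem,

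$$M(\lambda,w)=(V_0w^L-\lambda)w^{L_-}=V_0w^{L_+}-\lambda w^{L_-}.\tag{B1}$$

It differs by an analytic trace-class family from $M_0(\lambda)=P_-V_0P_--\lambda P_+$. By Eq. (A2), $M_0$ is invertible for $\lambda\ne0$. Thus

$$\Theta(\lambda,w)=\det\big(M_0(\lambda)^{-1}M(\lambda,w)\big)$$

is analytic on $\mathcal X=\{\lambda\ne0,\ 0<|w|<1\}$. It vanishes exactly where $M$ is not invertible. The order of a zero in $\lambda$ is unchanged when $M$ is multiplied on either side by analytic invertible operators [15].

Equation (A1) shows that $S^{-1}M(\lambda,w)S$ equals $M(G(\lambda,w))$ times a bounded invertible diagonal operator independent of $\lambda$, where

$$G(\lambda,w)=(\lambda e^{i\hbar/2}/w,\ we^{-i\hbar}).\tag{B2}$$

So $G$ preserves zeros and their orders.

**Lemma 1.** *For small $|w|$, the zeros of $\Theta(\cdot,w)$ are simple. They can be labeled by $j\in\mathbb Z$ so that $|\lambda_j|=|c_*||w|^j(1+O(|w|^{1/3}))$, uniformly in $j$, with $c_*\neq0$.*

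*Proof.* On the annulus $|w|^{2/3}\le|\lambda|\le|w|^{-2/3}$, divide the columns $l>0$ of $M$ by $\lambda$. The result is

$$V_0\mathbf 1_{L\le0}-\mathbf 1_{L>0}-\lambda\mathbf 1_{L=0}+O(|w|^{1/3}).$$

The block $l\ne0$ of the leading term is block triangular and invertible. The Schur complement on site 0 is therefore $c_*-\lambda+O(|w|^{1/3})$. Here $c_*$ is the Schur complement of $P_-V_0P_-$ in $\mathbf 1_{L\le0}V_0\mathbf 1_{L\le0}$. Both operators are invertible, so $c_*\ne0$.

Rouché's theorem gives exactly one zero in the annulus, at $c_*+O(|w|^{1/3})$. The map $G$ preserves $|w|$ and divides $|\lambda|$ by $|w|$, so its integer powers account for all other zeros. ∎

**Lemma 2.** *The set $\{\Theta=\partial_\lambda\Theta=0\}$ is discrete in $\mathcal X$. So is $\{\Theta(\lambda,w)=\Theta(\zeta\lambda,w)=0\}$, for each constant $\zeta\ne0,1$.*

*Proof.* Let $Z$ consist of the nonisolated points of either analytic set, and suppose $Z$ is nonempty. It is closed and $G$-invariant, and by Lemma 1 it avoids small $|w|$.

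Using $G$, choose a sequence in $Z$ that minimizes $|w|$ and satisfies $|w|\le|\lambda|\le1$. By compactness, the minimum is attained, say at $w_0$. The local parametrization of analytic curves gives a nonconstant holomorphic disk in $Z$ through the minimizing point. By the open mapping theorem, $w$ is constant on this disk. Thus $\Theta(\cdot,w_0)\equiv0$.

Applying $G$ gives $\Theta(\cdot,w_0e^{-ik\hbar})\equiv0$ for all $k$. These points accumulate inside the unit disk, so $\Theta\equiv0$. This contradicts Lemma 1. ∎

## Appendix C: Nondegeneracy at Real Quasimomentum

Here we connect the zeros of $\Theta$ to the physical Floquet states and prove Theorem 2.

Let $\Sigma=P_+-P_-$. By Eq. (A3), for almost every $b$,

$$C_b^2:=4\sum_{l,m\ \text{on opposite sides of the cut}}m^2Q_b(l,m)^2<\infty.$$

Fix such a $b$ for which the conclusions following Eq. (A3) also hold, and write $V=V_b$. Let $J=\sum_\lambda P_\lambda\Sigma P_\lambda$, the strong time average of $V^{-n}\Sigma V^n$. It is a self-adjoint contraction commuting with $V$, and

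$$\|(J-\Sigma)L\|\le\sup_n\|[\Sigma,V^n]L\|_{\rm HS}\le C_b.\tag{C1}$$

Since $J$ preserves each eigenspace, $\langle\varphi_j,JL\varphi_j\rangle=\mu_j\langle\varphi_j,J\varphi_j\rangle$. Using $\Sigma L=|L|$, we obtain $\langle\varphi_j,|L|\varphi_j\rangle\le|\mu_j|+C_b$. Unit vectors with bounded $\langle|L|\rangle$ form a precompact set. Hence only finitely many $j$ have $|\mu_j|\le R$, for any $R$.

**Lemma 3.** *Let $R>0$ differ from every $|\mu_j|$. Let $\delta\to0$ in any cone $|\delta|\le C\epsilon$, where $\epsilon=\operatorname{Im}\delta>0$. For small $\delta$, the zeros of $\Theta(\cdot,e^{i(b+\delta)})$ in the annulus $|\log|\lambda||\le R\epsilon$, counted with multiplicity, are exactly*

$$\lambda_j(1+i\delta\mu_j)+o(\epsilon),\qquad|\mu_j|<R.\tag{C2}$$

*Proof.* Up to a unitary factor on the right, $M$ equals

$$T=VA-\lambda B,\qquad A=e^{i\delta L_+},\qquad B=e^{i\delta L_-}.$$

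Both $A$ and $B$ are contractions. For a unit vector $\xi$ and $\lambda$ in the annulus, $V^\dagger JV=J$ gives

$$\langle A\xi,JA\xi\rangle-\langle B\xi,JB\xi\rangle=O(\epsilon+\|T\xi\|).$$

By Eq. (C1), both $(J-\Sigma)(A-1)$ and $(J-\Sigma)(B-1)$ have norm $O(\epsilon)$. We may therefore replace $J$ by $\Sigma$ in this difference. Since $B^\dagger\Sigma B-A^\dagger\Sigma A=1-e^{-2\epsilon|L|}$,

$$\langle\xi,(1-e^{-2\epsilon|L|})\xi\rangle\le C(\epsilon+\|T\xi\|).\tag{C3}$$

Now take any sequence $\delta\to0$ in the cone, with $\lambda$ in the annulus and $\lambda\to\lambda_*$. If unit vectors $\xi$ satisfy $\|T\xi\|=O(\epsilon)$, then Eq. (C3) gives $\limsup\|\mathbf 1_{|L|\ge N}\xi\|^2\le C/N$. A subsequence therefore converges in norm. Because $A,B\to1$ strongly, the limit is a unit vector in the range of $P=P_{\lambda_*}$. In particular, zeros can accumulate only at eigenvalues of $V$.

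Put $P^\perp=1-P$. Since $LP$ is bounded, the blocks $PTP^\perp$ and $P^\perp TP$ are $O(\epsilon)$. Moreover,

$$\|(P^\perp TP^\perp)^{-1}\|=o(1/\epsilon).\tag{C4}$$

To see this, suppose that unit vectors in $\operatorname{Ran}P^\perp$ had $\|P^\perp T\xi\|=O(\epsilon)$ along a subsequence. Then $\|T\xi\|=O(\epsilon)$, so they would have a unit limit in $\operatorname{Ran}P$, which is impossible. The block is Fredholm of index zero, so the resulting lower bound gives invertibility and Eq. (C4).

The Schur complement of $T$ on $\operatorname{Ran}P$ is consequently

$$PTP+o(\epsilon)=\lambda_*-\lambda+i\delta\lambda_*PLP+o(\epsilon).\tag{C5}$$

Thus every sequence of zeros has a subsequence of the form $\lambda_j(1+i\delta\mu_j)+o(\epsilon)$. Such a zero has $\log|\lambda|=-\epsilon\mu_j+o(\epsilon)$, which forces $|\mu_j|<R$.

Conversely, Eq. (C5) holds along every sequence and for arbitrarily large $R$, so it is uniform on disks $|\lambda-\lambda_*|\le C\epsilon$. Apply Rouché's theorem to its determinant on circles about $\lambda_j(1+i\delta\mu_j)$, with radius a small fixed multiple of $\epsilon$. This produces each zero in Eq. (C2) with the stated multiplicity. ∎

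We use the Luzin–Privalov theorem [16]: *a meromorphic function on a Jordan domain with rectifiable boundary vanishes identically if its nontangential limit is zero on a boundary set of positive length.*

*Proof of Theorem 2.* Suppose that the set of $b$ with $\lambda_i=\lambda_j$ or $\mu_i=\mu_j$, for some $i\ne j$, is not null. For almost every such $b$, choose a rational $R>\max(|\mu_i|,|\mu_j|)$ different from all $|\mu_k|$. By Lemma 3, there is a rational $h>0$ such that no zero has $|\log|\lambda||=R\epsilon$ when $|\operatorname{Re}\delta|\le\epsilon\le h$.

A countable partition gives a non-null set $\mathcal B$ of these $b$, with common $R$ and $h$ and with diameter less than $h$. The union of cones

$$\Omega=\{z:\operatorname{dist}(\operatorname{Re}z,\mathcal B)<\operatorname{Im}z<h\}$$

is a Jordan domain with rectifiable boundary. Its boundary has a horizontal tangent at almost every point of $\mathcal B$.

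For $z\in\Omega$, let $\lambda_1(z),\dots,\lambda_r(z)$ be the zeros of $\Theta(\cdot,e^{iz})$ with $|\log|\lambda||<R\operatorname{Im}z$. No zero crosses the edge of this annulus. By the argument principle, they are the roots of a monic polynomial with coefficients analytic in $\Omega$. Locally, where they are simple, put $\mu_j(z)=-i\partial_z\log\lambda_j(z)$, and define

$$D_1(z)=\prod_{i\ne j}(\lambda_i(z)-\lambda_j(z)),\qquad D_2(z)=\prod_{i\ne j}(\mu_i(z)-\mu_j(z)).$$

The function $D_1$ is analytic, and $D_1\not\equiv0$ by Lemma 2. The function $D_2$ is symmetric in the roots, so implicit differentiation shows that it is meromorphic in $\Omega$. If $D_2\equiv0$, one factor vanishes on a disk. Two distinct zeros then have a constant ratio there, again contradicting Lemma 2.

By Lemma 3, $D_1$ has nontangential limit $\prod(\lambda_i-\lambda_j)$ at almost every $b\in\mathcal B$, with the product taken over states having $|\mu|<R$. By Luzin–Privalov, this limit is nonzero for almost every such $b$.

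At those $b$, the zeros (C2) are separate analytic functions near the tip of each cone. Cauchy's estimate in a wider cone lets us differentiate Eq. (C2), giving $\mu_j(z)\to\mu_j$. So $D_2$ has nontangential limit $\prod(\mu_i-\mu_j)$, which is also nonzero almost everywhere on $\mathcal B$. This contradicts the choice of $\mathcal B$. ∎

## Appendix D: Late-Time Momentum of a Boosted Cloud

Here we prove Theorem 3. The method relates drift to the growth of a second moment, as was done for weak disorder in Ref. [2].

Let $U=FW=F^{1/2}U_{1/2}F^{-1/2}$. The momentum gained in $n$ kicks is

$$Z_n=U^{-n}pU^n-p=K\sin x+U^{-1}Z_{n-1}U.\tag{D1}$$

Absolutely convergent series in the operators $e^{i(kx+jp)}$, with $k,j\in\mathbb Z$, form an algebra. It contains $W$ and is preserved by conjugation with $F$, which sends $x$ to $x+p$. Hence $Z_n=\sum c^{(n)}_{kj}e^{i(kx+jp)}$.

The constant coefficient is $\tau(A)=\mathbb E\langle e_0,Ae_0\rangle$, a trace invariant under conjugation by $U$. We have

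$$\mathcal E_n:=\tau(Z_n^2)=\sum_{k,j}|c_{kj}^{(n)}|^2=\hbar^2\,\mathbb E\|LV_b^ne_0\|^2.$$

This sequence converges, by the argument of Appendix A with state $e_0$ and observable $L^2$. Equation (D1) gives

$$\mathcal E_{n-1}=\tau\big((Z_n-K\sin x)^2\big)=\mathcal E_n-2K\tau(Z_n\sin x)+K^2/2.$$

Parity gives $c^{(n)}_{-k,-j}=-c^{(n)}_{kj}$, and therefore

$$ic_{10}^{(n)}=\tau(Z_n\sin x)=\frac K4+\frac{\mathcal E_n-\mathcal E_{n-1}}{2K}\longrightarrow\frac K4.\tag{D2}$$

Let $\chi(k,t)=\langle e^{i(kx+tp)}\rangle$ in the undisplaced state. Including the initial half period of free flight, the displaced state has

$$\langle p\rangle_n-\langle p\rangle_0=\sum_{k,j}c_{kj}^{(n)}\,\chi(k,j+k/2)\,e^{i[k\phi+(j+k/2)q]}.\tag{D3}$$

This is $4\pi$-periodic in $q$. It converges pointwise by Theorem 1 and is uniformly bounded by Eq. (A5). Dominated convergence shows that the coefficient of $e^{i(\phi+q/2)}$ in $\Delta$ is $Ka/4i$.

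Time reversal sends $(n,q,p)$ to $(-n,-q,-p)$. Equality of the two limits in Eq. (3) therefore makes $\Delta$ odd in $q$. Oddness and reality fix the other three harmonics and give Eq. (4). Bessel's inequality gives Eq. (5).

For a Gaussian density $f(\beta)$ and a normalized cell function $u$ with Fourier coefficients $u_l$,

$$\chi(k,t)=\Big[\int f(\beta)e^{it\hbar\beta}d\beta\Big]\sum_l\bar u_{l+k}u_l\,e^{it\hbar(l+k/2)}=O(e^{-c(|k|+|t|)}).$$

Since $|c_{kj}^{(n)}|^2\le\sup_n\mathcal E_n$, the Fourier coefficients of $\Delta$ decay exponentially. So $\Delta$ is real analytic.

If $a\ne0$, Eq. (4) shows that $\int_0^{4\pi}\Delta\sin(q/2)\,dq$ is a nonzero analytic function of $\phi$. It has finitely many zeros per period. At every other $\phi$, the analytic periodic function $\Delta(\cdot,\phi)$ is not identically zero, so it too has finitely many zeros per period. ∎

The same algebra shows that Theorem 1 needs an arithmetic condition. At $\hbar=4\pi$, the operator $e^{ip}$ commutes with $W$, so $Z_n=K\sum_{j=0}^{n-1}\sin(x+jp)$. Take a smooth real wave function $\Psi$ supported in an interval shorter than $6\pi$. At $\alpha=1/2$ only the term $j=0$ contributes, and for all $n\ge1$,

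$$\langle p\rangle_n=K\int\Psi(x-\pi)\Psi(x+\pi)\sin x\,dx.$$

This is generally nonzero, so the packet never returns.

## Appendix E: The Localization Bound

Here we prove Eq. (A3) and the statements following it. Step 1 is a subharmonicity argument in the manner of Herman [17], and Step 3 uses Combes–Thomas weights [18]. Step 4 adapts the trace and Weyl-sum estimates of Shi and Wen [10]; see also Refs. [11,19]. Step 5 is a two-box argument [20], with eigenvalue transversality as in Refs. [10,11].

For $\Lambda=[-N,N]\cap\mathbb Z$, define the unitaries $W_\Lambda$ and $V_\Lambda$ by restricting the matrix $\cos x=(S+S^{-1})/2$ to $\Lambda$ before exponentiating. Cutting the two boundary bonds changes $V$ by a trace-norm amount bounded independently of $N$, by Duhamel's formula. The same holds after conjugation by $e^{sL}$ for fixed $s$.

**Step 1: a bound on transmission.** The determinant of $P_-V_\Lambda^nP_-$ is a Laurent polynomial in $w=e^{ib}$. In its Cauchy–Binet expansion, each intermediate set $I$ of $N$ sites contributes $w^{\sum_{l\in I}l}$. The lowest power occurs only when every $I=[-N,-1]$. Its coefficient has modulus $|\det P_-W_\Lambda P_-|^n$. Jensen's formula and unitarity give

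$$\mathbb E\log\det(1-|P_+V_\Lambda^nP_-|^2)\ge n\log\det(1-|P_+W_\Lambda P_-|^2).$$

As $N\to\infty$, these off-diagonal blocks converge in Hilbert–Schmidt norm, because their entries converge and are bounded by $C_ne^{-|l-m|}$. By Eq. (A2), the determinant on the right tends to a positive number $e^{-c_0}$. With $A_n=P_-V^nP_-$ acting on $\operatorname{Ran}P_-$, Fatou's lemma yields

$$\mathbb E\operatorname{Tr}(-\log A_n^\dagger A_n)\le c_0n.\tag{E1}$$

**Step 2: the asymptotic velocity vanishes.** In this step and the next, let $V=e^{i\vartheta}V_b$. By Eq. (A1), translation acts on the phases by the skew shift $(\vartheta,b)\mapsto(\vartheta+b-\hbar/2,\,b-\hbar)$. Bounded measurable operator families with this covariance form a von Neumann algebra with faithful trace $\tau(A)=\mathbb E\langle e_0,Ae_0\rangle$.

Put $X_n=V^{-n}LV^n-L=\sum_{j<n}V^{-j}X_1V^j$. Since $W^{-1}LW=L+\kappa\sin x$, we have $\|X_1\|\le\kappa$ and $\tau(X_1)=0$. By the mean ergodic theorem, $X_n/n$ converges in $L^2(\tau)$ to a bounded self-adjoint $v$ with $\tau(v)=0$.

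Suppose $v\ne0$. Then $\Pi=\mathbf 1_{v>2v_0}$ has $\tau(\Pi)>0$ for some $v_0>0$. Along a subsequence, for almost all phases, $V^{-n}LV^n/n\to v$ on finitely supported vectors, and hence in the strong resolvent sense. Apply a continuous function lying between $\mathbf 1_{t\le v_0}$ and $\mathbf 1_{t<2v_0}$. Dominated convergence gives

$$\mathbb E\|\mathbf 1_{L\le v_0n}V^n\Pi e_0\|^2\to0.$$

By covariance, $\mathbb E\|P_-V^n\Pi e_l\|^2\to0$ uniformly for $-v_0n\le l<0$. Also, $\mathbb E\|P_+\Pi e_l\|^2\to0$ as $l\to-\infty$. The positive contraction $B_n=P_-\Pi\,\mathbf 1_{-v_0n\le L<0}\,\Pi P_-$ therefore satisfies

$$\mathbb E\operatorname{Tr}B_n=v_0n\,\tau(\Pi)+o(n),\qquad\mathbb E\operatorname{Tr}(B_nA_n^\dagger A_n)=o(n).$$

For every $R$ we have $-\log t\ge R-e^Rt$, so

$$\operatorname{Tr}(-\log A_n^\dagger A_n)\ge R\operatorname{Tr}B_n-e^R\operatorname{Tr}(B_nA_n^\dagger A_n).$$

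Equation (E1) now gives $c_0\ge Rv_0\tau(\Pi)$ for every $R$, a contradiction. Thus $v=0$ and $\tau|X_n|=o(n)$.

**Step 3: cofactors decay.** Put $V_{[s]}=e^{sL}Ve^{-sL}$, $\ell(A)=\tau\log|A|$, and $\ell_+(A)=\tau\log_+|A|$. We use the standard determinant and singular-value relations [21]

$$\ell(AB)=\ell(A)+\ell(B),\qquad\ell_+(AB)\le\ell_+(A)+\ell_+(B),$$

$$\ell(1-A)\le\log2+\ell_+(A),\qquad\ell_+(1+A)\le\tau|A|.$$

Shifting $\vartheta$ shows that $\ell(1-\zeta V_{[s]})$ is the same for all $|\zeta|=1$. Factoring over roots of unity gives

$$kn\,\ell(1-V_{[s]})=\ell(1-V_{[s]}^{kn})\le\log2+k\,\ell_+(V_{[s]}^n).$$

Let $k\to\infty$ and use $V_{[s]}^n=V^n(1+sX_n+O_n(s^2))$. Then

$$\ell(1-V_{[s]})\le|s|\,\tau|X_n|/n+O_n(s^2).$$

By Step 2, we can choose $n$ large and then fix $s>0$ so that $\ell(1-V_{[\pm s]})<s/8$. By monotone convergence, some $\eta>0$ satisfies $\frac12\tau\log(|1-V_{[\pm s]}|^2+\eta^2)<s/8$.

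The corresponding normalized trace in $\Lambda$ converges to this trace uniformly in the phases. To see this, approximate the logarithm by a polynomial. The box trace is then a Birkhoff sum of a continuous function, up to $O(1)$, and the irrational skew shift is uniquely ergodic [22].

The norm of an adjugate matrix is the product of all singular values but the smallest. Hence

$$\|\operatorname{adj}(1-V_{\Lambda,[\pm s]})\|\le\eta^{-1}\det(|1-V_{\Lambda,[\pm s]}|^2+\eta^2)^{1/2}\le Ce^{sN/4}.$$

Undo the conjugation, set $\lambda=e^{-i\vartheta}$, and return to $V=V_b$. Uniformly in $b$ and $|\lambda|=1$,

$$|\operatorname{adj}(\lambda-V_\Lambda)_{j0}|\le Ce^{sN/4-s|j|}.\tag{E2}$$

**Step 4: determinants are not too small.** Let $h_n(b)=\langle e_0,V_b^ne_0\rangle$. Equation (A1) and the trace-norm bound give

$$\operatorname{Tr}V_\Lambda^n=\sum_{l\in\Lambda}e^{in(bl-\hbar l^2/2)}h_n(b-\hbar l)+O(n).$$

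Since $|h_n'|\le\sum_{j<n}\|LV^je_0\|\le\kappa n^2$, the Fourier coefficients of $h_n$ have absolute sum $O(n^2)$. Each contributes a quadratic Weyl sum. By van der Corput's inequality [23] and Eq. (2), for real $t$ and $1\le H\le N$,

$$\Big|\sum_{l\in\Lambda}e^{i(tl-n\hbar l^2/2)}\Big|^2\le C\big[N^2/H+N(nH)^\nu\big].$$

Taking $H=\lfloor N^{1/(1+\nu)}\rfloor$ gives $|\operatorname{Tr}V_\Lambda^n|\le Cn^{2+\nu/2}N^{1-1/(2+2\nu)}$.

By the Erdős–Turán inequality [23], the number of eigenvalues in any arc differs from its uniform value by at most

$$C\Big[\frac Nk+\sum_{n\le k}\frac{|\operatorname{Tr}V_\Lambda^n|}{n}\Big]\le CN^{1-2\sigma}$$

for some $\sigma>0$, when $k$ is a small power of $N$.

Set $d=e^{-N^\sigma}$. The function $\log\max(|\lambda-e^{i\theta}|,d)$ has nonnegative mean and variation $O(N^\sigma)$. Integrating it against the eigenvalue count gives

$$|\det(\lambda-V_\Lambda)|\ge e^{-CN^{1-\sigma}}\quad\text{on}\quad\mathcal G=\{|\lambda|=1:\operatorname{dist}(\lambda,\operatorname{spec}V_\Lambda)\ge d\}.\tag{E3}$$

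**Step 5: two distant boxes.** For $\lambda\in\mathcal G$, put $g_\lambda=(\lambda-V_\Lambda)^{-1}e_0$, extended by zero. Then

$$e_0=(\lambda-V)g_\lambda+r_\lambda,\qquad r_\lambda=(V-V_\Lambda)g_\lambda.$$

The power series of $We_j$ and $W_\Lambda e_j$ agree through order $N-|j|$, so $\|(V-V_\Lambda)e_j\|_{\ell^1}\le Ce^{-s(N-|j|)}$. Cramer's rule and Eqs. (E2)–(E3) give

$$\sum_k\sup_{\lambda\in\mathcal G}|r_\lambda(k)|\le Ce^{-sN/2}.$$

The spectral theorem gives $E_b(d\lambda)e_0=\sum_kr_\lambda(k)E_b(d\lambda)e_k$ on $\mathcal G$. For every unit vector $\xi$, the total variation therefore obeys

$$|\langle\xi,E_b(\cdot)e_0\rangle|(\mathcal G)\le Ce^{-sN/2}.\tag{E4}$$

By Eq. (A1), the same holds for a box centered at any site.

Take boxes centered at $0$ and $l$, with $N=\lfloor|l|/3\rfloor$. Their eigenphases can be chosen analytic in $b$, with derivatives $\langle L\rangle$. A difference of eigenphases from the two boxes is thus monotone, with slope of modulus between $|l|/3$ and $5|l|/3$. It lies within $O(d)$ of $2\pi\mathbb Z$ on a set of $b\in[0,2\pi]$ of measure $O(d)$.

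Outside a set of measure $CN^2d$, the two spectra are therefore $2d$ apart, and their two sets $\mathcal G$ cover the circle. Equation (E4) then gives $Q_b(l,0)\le Ce^{-sN/2}$. Using $Q_b\le1$ on the exceptional set, and translating, proves Eq. (A3).

For almost every $b$ we now have $\sum_lQ_b(l,m)^2<\infty$ for all $m$. Each orbit $\{V^ne_m\}$ is precompact, so the spectrum is pure point.

Finally, the Borel–Cantelli lemma shows that, for almost every $b$ and each $m$, the boxes at $m$ and $l$ have separated spectra for all large $|l|$. By Eq. (E4), every eigenprojection then satisfies

$$\min(\|P_\lambda e_m\|,\|P_\lambda e_l\|)\le Ce^{-c|l-m|}.$$

Choosing $m$ with $P_\lambda e_m\ne0$ gives exponential decay of $\|P_\lambda e_l\|$. ∎
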